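\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Divergence of multi-parameter multiple ergodic averages]
{On the failure of the multi-parameter Furstenberg--Bergelson--Leibman conjecture}
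\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that multiple ergodic averages of three bounded functions, taken over rectangles with independent side lengths, can diverge almost everywhere. This disproves the Furstenberg--Bergelson--Leibman conjecture in the multi-parameter form stated by Bourgain, Mirek, Stein and Wright. In our example the iterates are linear, the transformations commute, and the action is mixing of all orders.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Dunford \cite{Du} and Zygmund \cite{Zy} proved the following multi-parameter version of Birkhoff's theorem.

\begin{theorem}
\label{DZ}
Let $T,S$ be measure preserving transformations of a probability space $(X,\mu)$, and let $f\in L^p(X)$ with $p>1$. Then
$$\frac1{NM}\sum_{n=1}^N\sum_{m=1}^M f(T^nS^mx)$$
converges for almost every $x$ as $\min(N,M)\to\infty$.
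\end{theorem}

This paper is concerned with what happens when $f$ is replaced by a product of several functions. Write $\avg_{t\in Q}$ for the average over a finite set $Q$, and put $[N]:=\{1,\dots,N\}$. The expected answer was stated by Bourgain, Mirek, Stein and Wright \cite[Section 1.3]{BMSW} as the general form of the Furstenberg--Bergelson--Leibman conjecture.

\begin{conjecture}
\label{FBL}
Let $T_1,\dots,T_r$ be invertible measure preserving transformations of a probability space $(X,\mu)$ which generate a nilpotent group. Let $P_{l,j}$ be integer polynomials in $k$ variables, and let $f_1,\dots,f_d\in L^\infty(X)$. Then
$$\avg_{t\in[N_1]\times\dots\times[N_k]}\ \prod_{j=1}^d f_j\big(T_1^{P_{1,j}(t)}\cdots T_r^{P_{r,j}(t)}x\big)$$
converges for almost every $x$ as $\min(N_1,\dots,N_k)\to\infty$.
\end{conjecture}

The case $k=1$ is the original conjecture of Bergelson and Leibman \cite{BL}. Convergence in norm holds for all $k$, by the work of Walsh \cite{Wa} and Zorin-Kranich \cite{ZK}. For one function and one transformation, Conjecture \ref{FBL} is the main theorem of \cite{BMSW}; see \cite{KLMP}, \cite{HKLMSW} for further multi-parameter results with one function. For several functions, the progress has concerned averages with a single scale. We mention Bourgain's double recurrence theorem \cite{Bo}, the polynomial theorems of \cite{KMT}, \cite{KMPWW}, the theorem of Demeter and Thiele \cite{DT} on bilinear averages of $\Z^2$ actions over squares, and the recent preprint \cite{OA} on averages of any length for a mixing transformation.

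We show that Conjecture \ref{FBL} is false for every $k\ge2$.

\begin{theorem}
\label{main}
There are commuting invertible measure preserving transformations $T_0,T_1,S_0,S_1$ of a probability space $(X,\mu)$, generating a $\Z^4$ action which is mixing of all orders, and measurable functions $f,g,h:X\to\{-1,1\}$, with the following property. As $\min(N,M)\to\infty$, the averages
\begin{equation}
\label{tri}
A_{N,M}(x):=\frac1{NM}\sum_{n=1}^N\sum_{m=1}^M f(T_0^nS_1^mx)\,g(T_1^nS_0^mx)\,h(T_1^nS_1^mx)
\end{equation}
tend to $0$ in $L^2(X)$, while for almost every $x$
$$\limsup A_{N,M}(x)\ge\frac14,\qquad \liminf A_{N,M}(x)\le-\frac14 .$$
\end{theorem}

With a fourth function the two bounds become $1$ and $-1$. The divergence can be arranged along any prescribed family of rectangles which is not essentially a finite union of nested families. In particular it occurs for rectangles whose eccentricity grows arbitrarily slowly. All proofs are elementary.

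Our construction needs two independent scales. It says nothing about the case $k=1$ of Conjecture \ref{FBL}, or about the case $N_1=\dots=N_k$.

\section{Classification}

A counterexample with $k=2$ gives one for each larger $k$, by adding variables on which nothing depends. We therefore take $k=2$, commuting transformations and linear iterates. We sort the resulting problems by the family of rectangles and by the number of functions.

\begin{definition}
A set $\RR\subseteq\N^2$ is called wide if for all $K,\Lambda\in\N$ it contains pairs $(N_1,M_1),\dots,(N_K,M_K)$ with
\begin{equation}
\label{stair}
N_1,M_K\ge\Lambda,\qquad N_{k+1}\ge\Lambda N_k,\qquad M_k\ge\Lambda M_{k+1}\qquad(1\le k<K).
\end{equation}
\end{definition}

The product of two infinite sets is wide. So is the set
$$\{(N,M):\ \max(N/M,M/N)\le\omega(\min(N,M))\},$$
for any function $\omega$ tending to infinity: take $N_k=\Lambda^kP$ and $M_k=\Lambda^{K+1-k}P$ with $P$ large.

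Sets which are not wide lead to problems with one scale. Indeed, suppose \eqref{stair} has no solution in $\RR$ for some $K,\Lambda$. Discard the pairs with $\min(N,M)<\Lambda$ and round both entries of the others down to powers of two. In the resulting set all antichains have bounded size, since a long antichain can be thinned out to give \eqref{stair}. By Dilworth's theorem this set is a finite union of chains.

Fix a wide set $\RR$, and let $d$ be the number of functions.

\begin{itemize}
\item Case 1. $d=1$. The averages converge, by Theorem \ref{DZ}.

\item Case 2. $d=2$. We do not decide this case over $\Z$. In Section \ref{sec:walsh} we show that convergence fails in its Walsh model, where $\Z$ is replaced by an infinite vector space over the field with two elements.

\item Case 3. $d=3$. The averages \eqref{tri} can diverge almost everywhere along $\RR$. The transformations $T_0,S_0$ play an essential role in the proof. When both are the identity, \eqref{tri} is a cubic average, whose convergence for $N=M$ was proved by Donoso and Sun \cite{DS}.

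\item Case 4. $d\ge4$. Already for $d=4$, averages of functions of modulus one can oscillate between $-1$ and $1$ along $\RR$ almost everywhere.
\end{itemize}

The configuration \eqref{stair} is the staircase of Bohr and Saks \cite{Sa} from the differentiation theory of integrals. The distinction between families that do and do not contain long staircases, and the use of Rademacher functions adapted to them, go back to Stokolos \cite{St}. We will use sums of products of Rademacher functions along a staircase. These are relatives of the function $e^{i\lambda xy}$, with which Fefferman \cite{Fe} produced divergent double Fourier series, and with which Muscalu, Pipher, Tao and Thiele \cite{MPTT} showed that the bi-parameter bilinear Hilbert transform is unbounded.

Those examples all show that some operator is unbounded. Here the functions and their averages are bounded by one, so a different mechanism is needed. We use the staircase to store a list of sign patterns, one for each rectangle, and let each point pick the rectangle whose pattern cancels its own.

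\section{The Cases 3 and 4}
\label{sec:main}

We treat the two cases together. Elements $i=(i_1,i_2)$ of $\{0,1\}^2$ will be written as words of length two. Put
$$I:=\{01,10,11\},\quad c:=\tfrac14\quad\text{in Case 3},\qquad I:=\{00,01,10,11\},\quad c:=1\quad\text{in Case 4}.$$
The following result contains Theorem \ref{main}.

\begin{theorem}
\label{main2}
Let $\RR$ be wide. There are commuting transformations $T_0,T_1,S_0,S_1$ generating a probability preserving $\Z^4$ action on $(X,\mu)$ which is mixing of all orders, and mean zero functions $f_i:X\to\{-1,1\}$, $i\in I$, such that the averages
\begin{equation}
\label{gen}
A_{N,M}(x):=\avg_{(n,m)\in[N]\times[M]}\ \prod_{i\in I}f_i(T_{i_1}^nS_{i_2}^mx)
\end{equation}
tend to $0$ in $L^2(X)$ as $\min(N,M)\to\infty$, while for almost every $x$
\begin{equation}
\label{div}
\limsup_{\substack{(N,M)\in\RR\\ \min(N,M)\to\infty}}A_{N,M}(x)\ge c,\qquad
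\liminf_{\substack{(N,M)\in\RR\\ \min(N,M)\to\infty}}A_{N,M}(x)\le -c .
\end{equation}
In Case 4 the four functions $f_i$ are equal.
\end{theorem}

Write the points of $\Z^4$ as $z=(\tau,u,w)$, with $\tau\in\Z^2$ and $u,w\in\Z$, and let $|z|$ be the maximum norm. For $t=(n,m)$ define
$$L_it:=(t,\,i_1n,\,i_2m)\in\Z^4 .$$
Let $\F:=\Z/2\Z$. The proof exploits two features of the four points $L_it$: they have the same coordinate $\tau$, and their coordinates $(u,w)$ are the corners of a rectangle. Thus if $U(z)=\Psi(\tau)\rho(u)\rho'(w)$ is a product of $\F$-valued functions, then
\begin{equation}
\label{corner}
\sum_{i\in\{0,1\}^2}U(L_it)=\Psi(t)\big(\rho(n)+\rho(0)\big)\big(\rho'(m)+\rho'(0)\big).
\end{equation}
When $\rho$ and $\rho'$ vary slowly, this vanishes unless both $n$ and $m$ are large. We can therefore attach one such term to each rectangle of a staircase, in such a way that each rectangle sees only its own term. The functions $\Psi$ are completely at our disposal.

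\subsection{Random fields}

Let $V:=\F^I$ in Case 3, and $V:=\{(0,0,0,0),(1,1,1,1)\}\subset\F^I$ in Case 4. In both cases let
$$V_0:=\Big\{v\in V:\ \sum_{i\in I}v_i=0\Big\}.$$
Our space is $X:=V^{\Z^4}$. For $j=0,1$, let $T_j$ be the shift by $((1,0),j,0)$ and $S_j$ the shift by $((0,1),0,j)$. These four vectors form a basis of $\Z^4$. Let $f_i(x):=(-1)^{x_i(0)}$. Then \eqref{gen} becomes
$$A_{N,M}(x)=\avg_{t\in[N]\times[M]}(-1)^{\sum_{i\in I}x_i(L_it)},$$
and it remains to construct the measure $\mu$.

\begin{definition}
A field is a random element $\varphi$ of $X$ whose law is shift invariant.

A field is balanced if, for every function $\eta:\Z^2\to V_0$, the random function $(\tau,u,w)\mapsto\varphi(\tau,u,w)+\eta(\tau)$ has the same law as $\varphi$.

A field is a block factor, of range $H\ge1$, if
\begin{equation}
\label{block}
\varphi(z)=G\big((\zeta(z+h))_{|h|\le H}\big)
\end{equation}
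for some measurable $G$ and some independent identically distributed variables $\zeta(z)$, $z\in\Z^4$, with values in a standard Borel space.
\end{definition}

The restrictions of a block factor to sets at mutual distance larger than $2H$ are independent. For two fields, define
$$d_s(\varphi,\psi):=\sup_{C}\big|\Prob(\varphi\in C)-\Prob(\psi\in C)\big|,$$
where $C\subseteq X$ ranges over the sets that depend on at most $s$ sites of $\Z^4$. There is no restriction on the location of these sites. The quantity $d_s$ depends only on the two laws, and it satisfies the triangle inequality.

For a finite set $\cS\subset\RR$ and $\epsilon>0$ put
$$O(\cS,\epsilon):=\Big\{x\in X:\ \max_{(N,M)\in\cS}A_{N,M}(x)\ge c-\epsilon,\ \ \min_{(N,M)\in\cS}A_{N,M}(x)\le-c+\epsilon\Big\}.$$
This set depends on finitely many sites. The main step is the following.

\begin{proposition}
\label{step}
Let $\varphi$ be a balanced block factor, $s\in\N$ and $0<\epsilon<1$. There are a balanced block factor $\varphi'$ and a finite set $\cS\subset\RR\cap[s,\infty)^2$ such that
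\begin{equation}
\label{goal}
d_s(\varphi,\varphi')\le\epsilon,\qquad \Prob\big(\varphi'\in O(\cS,\epsilon)\big)\ge1-\epsilon .
\end{equation}
\end{proposition}

The proof is given in Sections \ref{sec:indep} and \ref{sec:proof}.

\subsection{Deducing Theorem \ref{main2} from Proposition \ref{step}}

Let $\varphi^0$ consist of independent variables, uniformly distributed on $V$. This is a balanced block factor. For $j\ge1$, obtain $\varphi^j$ and $\cS_j$ by applying Proposition \ref{step} to $\varphi^{j-1}$, with $\epsilon=2^{-j}$ and $s=s_j$, and put $O_j:=O(\cS_j,2^{-j})$. Here $s_j\ge j$ is chosen so large that each of $O_1,\dots,O_{j-1}$ depends on at most $s_j$ sites.

For each $s$, the sequence $\varphi^j$ is Cauchy with respect to $d_s$. Hence the laws of $\varphi^j$ converge to a shift invariant probability measure $\mu$ on $X$, and
\begin{equation}
\label{unif}
d_s(\varphi^j,\mu)\le2^{-j}\qquad(j\ge s).
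\end{equation}
Each $f_i$ has mean zero, because the fields are balanced and $V_0$ contains a vector with $v_i=1$. By the choice of the numbers $s_l$,
$$\mu(O_j)\ge1-2^{-j}-\sum_{l>j}2^{-l}=1-2^{1-j}.$$
The Borel--Cantelli lemma shows that almost every $x$ lies in $O_j$ for all large $j$. Since $\cS_j\subset[j,\infty)^2$, this proves \eqref{div}.

Next, let $C_1,\dots,C_r$ be cylinder sets, and let $s$ be the sum of the numbers of sites on which they depend. Write $C^z$ for the shift of $C$ by $z$. Fix $j\ge s$. If $z_1,\dots,z_r$ are far enough from each other, the sets $C_l^{z_l}$ are independent under the law of the block factor $\varphi^j$. Then \eqref{unif} gives
$$\Big|\mu\big(C_1^{z_1}\cap\dots\cap C_r^{z_r}\big)-\prod_{l=1}^r\mu(C_l)\Big|\le(r+1)2^{-j}.$$
Since $j$ is arbitrary and cylinder sets are dense, $\mu$ is mixing of all orders.

Finally, $\|A_{N,M}\|_2^2$ is the average over $t,t'\in[N]\times[M]$ of the integral of a product of mean zero functions, shifted by the vectors $L_it$ and $L_it'$, $i\in I$. Write $t=(n,m)$ and $t'=(n',m')$. The mutual distances of these vectors are at least $\min(n,m,n',m',|t-t'|)$. Mixing of all orders therefore gives $\|A_{N,M}\|_2\to0$. This proves Theorem \ref{main2}.

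\subsection{Restoring independence}
\label{sec:indep}

We first show that it suffices to find a balanced field $\varphi'$ satisfying \eqref{goal}, without asking that it be a block factor. We use the standard random partition of a lattice by minimal labels.

Let $\psi$ be a field and $B\in\N$. For each $y\in\Z^4$ take a copy $\psi^y$ of $\psi$ and a uniform variable $\xi(y)\in[0,1]$, all independent. Let $\gamma(z)$ be the point of the cube $\{y:|y-z|\le B\}$ where $\xi$ is smallest, and define
$$\psi^{[B]}(z):=\psi^{\gamma(z)}(z-\gamma(z)).$$

\begin{lemma}
\label{cells}
Let $\varphi,\psi$ be fields and $s\in\N$.
\begin{itemize}
\item[(a)] $\psi^{[B]}$ is a block factor, and it is balanced if $\psi$ is.
\item[(b)] $d_s(\varphi^{[B]},\psi^{[B]})\le s\,d_s(\varphi,\psi)$.
\item[(c)] $\Prob(\psi^{[B]}\in C)\to\Prob(\psi\in C)$ as $B\to\infty$, for each cylinder set $C$.
\item[(d)] If $\varphi$ is a block factor, then $d_s(\varphi^{[B]},\varphi)\to0$ as $B\to\infty$.
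\end{itemize}
\end{lemma}

\begin{proof}
The field $\psi^{[B]}$ has the form \eqref{block} with $\zeta(y)=(\xi(y),\psi^y)$ and range $B$. Call the level sets of $\gamma$ cells. Conditionally on $\xi$, the restrictions of $\psi^{[B]}$ to the cells are independent, and each has the law of the restriction of $\psi$ to that cell. This gives (a). It also gives (b), because a set of $s$ sites meets at most $s$ cells, and total variation distance is subadditive under products.

We have $\gamma(z)=\gamma(z')$ whenever the minimum of $\xi$ over the union of the two cubes is attained in their intersection. Hence
$$\Prob(\gamma(z)\ne\gamma(z'))\le4|z-z'|/B .$$
So a fixed finite set lies in one cell with probability tending to one, which gives (c).

For (d), let $H$ be the range of $\varphi$ and let $E$ be a set of at most $s$ sites. Outside an event of probability $8s^2H/B$, any two points of $E$ at distance at most $2H$ lie in the same cell. Then the parts into which the cells divide $E$ are more than $2H$ apart, so the restrictions of $\varphi$ to them are independent. For such $\xi$ the conditional law of $\varphi^{[B]}|_E$ is the law of $\varphi|_E$. Thus $d_s(\varphi^{[B]},\varphi)\le8s^2H/B$.
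\end{proof}

Suppose a balanced field $\psi$ satisfies \eqref{goal} with $\epsilon/(2s)$ in place of $\epsilon$. By Lemma \ref{cells}, the balanced block factor $\psi^{[B]}$ satisfies \eqref{goal} for large $B$. This is the reduction we wanted.

\subsection{The proof of Proposition \ref{step}}
\label{sec:proof}

Let $\varphi$ be given by \eqref{block}. Put $\delta:=\epsilon/10$ and $\kappa:=(2H+1)^4$, and fix integers $R,R',D$ with
\begin{equation}
\label{param}
R\ge(s\kappa)^2/\delta,\qquad R'\ge4\kappa R/\delta,\qquad D\ge4s^2H/\delta .
\end{equation}
A \emph{pattern} is a function $\Psi:\{0,\dots,R'-1\}^I\to\F$. The patterns form a finite group $\PP$ under addition, which contains the constants. Choose $q\in\N$ with
\begin{equation}
\label{rep}
|\PP|(1-\delta^2)^q\le\delta,
\end{equation}
and let $\Psi_1,\dots,\Psi_K$ be a list in which each pattern occurs $q$ times. This list is not random.

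The last parameter is $\Lambda\ge s$. Choose $\cS=\{(N_k,M_k):1\le k\le K\}\subset\RR$ satisfying \eqref{stair}, and put $Q_k:=[N_k]\times[M_k]$. We write $o(1)$ for quantities that tend to zero as $\Lambda\to\infty$, with all earlier parameters fixed. All random choices made below are mutually independent.

\subsubsection{Discretization}

We replace $\varphi$ by an almost periodic field, whose values along the points $L_it$ are described by a single pattern.

Choose $\theta\in\R/\Z$ and $\alpha\in(\R/\Z)^4$ uniformly. We use the classical fact that the variables $\theta+\alpha\cdot z$, $z\in\Z^4$, are uniform and pairwise independent. Indeed, each is uniform conditionally on $\alpha$, and $\alpha\cdot(z-z')$ is uniform for $z\ne z'$. Let $\zeta_0,\dots,\zeta_{R-1}$ be independent copies of $\zeta(0)$. With $\{y\}$ denoting the fractional part, define
$$\ell(z):=\lfloor R\{\theta+\alpha\cdot z\}\rfloor,\qquad
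\tilde\varphi(z):=G\big((\zeta_{\ell(z+h)})_{|h|\le H}\big).$$
Choose also uniform points $\theta_i\in\R/\Z$ for $i\in I$, and define
$$\chi(\tau):=\big(\lfloor R'\{\theta_i+\alpha\cdot L_i\tau\}\rfloor\big)_{i\in I}\in\{0,\dots,R'-1\}^I,\qquad\tau\in\Z^2 .$$

\begin{lemma}
\label{pattern}
There is a random pattern $\Psi^\sharp$ with the following property. With probability $1-o(1)$, for every $k$ the identity
\begin{equation}
\label{noise}
\sum_{i\in I}\tilde\varphi_i(L_it)=\Psi^\sharp(\chi(t))
\end{equation}
holds for all but at most $2\delta|Q_k|$ points $t\in Q_k$.
\end{lemma}

\begin{proof}
We have $\tilde\varphi(z)=\Phi(\theta+\alpha\cdot z)$, where $\Phi:\R/\Z\to V$ is the random step function
$$\Phi(y):=G\big((\zeta_{\lfloor R\{y+\alpha\cdot h\}\rfloor})_{|h|\le H}\big).$$
Define
$$\Psi^\sharp\big((j_i)_{i\in I}\big):=\sum_{i\in I}\Phi_i(\theta-\theta_i+j_i/R').$$
For each $t$ and $i$, we have $\theta-\theta_i+\chi_i(t)/R'=\theta+\alpha\cdot L_it-\beta$ modulo one, for some $0\le\beta<1/R'$. Moreover $\lfloor R\{y-\beta\}\rfloor=\lfloor R\{y\}\rfloor$ whenever $\{Ry\}\ge R/R'$. Hence \eqref{noise} can only fail if
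\begin{equation}
\label{exc}
\{R(\theta+\alpha\cdot(L_it+h))\}<R/R'
\end{equation}
for some $i\in I$ and $|h|\le H$.

For fixed $i$ and $h$, the events \eqref{exc} have probability $R/R'$ and are pairwise independent as $t$ varies. Let $Y_{i,h}$ be the proportion of $t\in Q_k$ that satisfy \eqref{exc}. By \eqref{param}, the sum $\sum_{i,h}Y_{i,h}$ has mean at most $4\kappa R/R'\le\delta$. Its standard deviation is at most $4\kappa|Q_k|^{-1/2}\le4\kappa/\Lambda$. By Chebyshev's inequality it exceeds $2\delta$ with probability $o(1)$. We conclude by a union bound over $k$, since $K$ does not depend on $\Lambda$.
\end{proof}

\subsubsection{The staircase}

Choose $\omega_k\in\Z/2N_k\Z$ and $\omega_k'\in\Z/2M_k\Z$ uniformly. Define the $\F$-valued functions
$$\rho_k(u):=\Big\lfloor\frac{u+\omega_k}{N_k}\Big\rfloor\bmod2,\qquad
\rho'_k(w):=\Big\lfloor\frac{w+\omega'_k}{M_k}\Big\rfloor\bmod2,$$
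and, for $t=(n,m)$,
$$r_k(t):=\big(\rho_k(n)+\rho_k(0)\big)\big(\rho'_k(m)+\rho'_k(0)\big).$$

\begin{lemma}
\label{staircase}
With probability at least $1-\delta-o(1)$, both of the following hold.
\begin{itemize}
\item[(a)] If $l\ne k$, then $r_l=0$ on $Q_k$.
\item[(b)] For every $\Psi\in\PP$ there is $k$ such that $\Psi_k=\Psi$, and $r_k(t)=1$ for all but at most $2\delta|Q_k|$ points $t\in Q_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu_k$ be the least positive integer with $\rho_k(\nu_k)\ne\rho_k(0)$, and define $\nu'_k$ in the same way from $\rho'_k$. These variables are independent, and uniform on $[N_k]$ and $[M_k]$ respectively.

By \eqref{stair}, outside an event of probability $2K/\Lambda$ we have $\nu_{k+1}>N_k$ and $\nu'_k>M_{k+1}$ for all $k<K$. In that case, let $(n,m)\in Q_k$. If $l>k$ then $n\le N_{l-1}<\nu_l$, and if $l<k$ then $m\le M_{l+1}<\nu'_l$. Either way $r_l(n,m)=0$, so (a) holds.

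For $(n,m)\in Q_k$ we have $r_k(n,m)=1$ exactly when $n\ge\nu_k$ and $m\ge\nu_k'$. Call $k$ active if $\nu_k\le\delta N_k+1$ and $\nu'_k\le\delta M_k+1$. For active $k$, the function $r_k$ has at most $2\delta|Q_k|$ zeros in $Q_k$. The indices are active independently, each with probability at least $\delta^2$. By \eqref{rep}, the probability that some pattern has no active index is at most $\delta$.
\end{proof}

\subsubsection{The perturbed field}

Partition the $u$ axis into intervals of length $D$, with a uniformly random offset modulo $D$, and do the same for the $w$ axis. Let $a(u)$ and $b(w)$ be constant on these intervals, and let $e(u,w)$ be constant on their products. All values of $a,b,e$ are chosen independently and uniformly in $\F$. These three functions only matter in Case 3. Put
$$U(\tau,u,w):=a(u)+b(w)+\sum_{k=1}^K\Psi_k(\chi(\tau))\,\rho_k(u)\,\rho'_k(w).$$
Each of $a(0),a(n),b(0),b(m)$ occurs twice in the sum of $U$ over the four points $L_it$. So \eqref{corner} gives
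\begin{equation}
\label{four}
\sum_{i\in\{0,1\}^2}U(L_it)=\sum_{k=1}^K\Psi_k(\chi(t))\,r_k(t).
\end{equation}

In Case 4 we let $\sigma_i:=U$ for all $i\in I$. In Case 3 this choice would not take values in $V_0$, and we let instead
$$\sigma_{11}:=U,\qquad\sigma_{10}:=eU,\qquad\sigma_{01}:=(1+e)U .$$
In both cases $\sigma(z)\in V_0$ for each $z$. Finally, let $\eta(\tau)$, $\tau\in\Z^2$, be independent and uniform in $V_0$, and define
$$\varphi'(z):=\tilde\varphi(z)+\sigma(z)+\eta(\tau).$$

Shifting $\varphi'$ by $z_0=(\tau_0,u_0,w_0)$ amounts to adding $\alpha\cdot z_0$ to $\theta$, adding $\alpha\cdot L_i\tau_0$ to $\theta_i$, and shifting the functions $\rho_k,\rho_k',a,b,e,\eta$. This preserves the joint law of all our choices, so $\varphi'$ is a field. The term $\eta$ makes it balanced. It remains to verify the two inequalities in \eqref{goal}.

\subsubsection{Comparison of the laws}

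\begin{lemma}
\label{close}
We have $d_s(\varphi,\varphi')\le2\delta+o(1)$.
\end{lemma}

\begin{proof}
Let $E$ be a set of at most $s$ sites, and consider the following two events.
\begin{itemize}
\item[(i)] The map $\ell$ is injective on $\{z+h:z\in E,\ |h|\le H\}$.
\item[(ii)] Whenever $z,z'\in E$ and $|z-z'|\le2H$, each of the functions $a,b,e,\rho_k,\rho_k'$ takes the same value at $z$ and at $z'$.
\end{itemize}
By pairwise independence, (i) fails with probability at most $(s\kappa)^2/R\le\delta$. The event (ii) fails with probability at most $s^2(4H/D+4KH/\Lambda)\le\delta+o(1)$. Both bounds are uniform in $E$.

Condition on all choices except $\zeta_0,\dots,\zeta_{R-1}$. This determines whether (i) and (ii) hold. It also determines $\sigma+\eta$, because the list $\Psi_1,\dots,\Psi_K$ is not random. Suppose that (i) and (ii) hold. By (i), the conditional law of $\tilde\varphi|_E$ is the law of $\varphi|_E$.

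Join two points of $E$ if their distance is at most $2H$, and consider the connected components of the resulting graph. By (ii), on each component $\sigma+\eta$ agrees with a $V_0$-valued function of $\tau$ alone. The restrictions of $\varphi$ to the components are independent. Since $\varphi$ is balanced, the law of each restriction is unchanged by adding such a function. Hence the conditional law of $\varphi'|_E$ is also the law of $\varphi|_E$.
\end{proof}

\subsubsection{Selection of the rectangle}

The contribution of $\eta$ to the sum over $i\in I$ vanishes, so
$$\Sigma(t):=\sum_{i\in I}\varphi'_i(L_it)=\sum_{i\in I}\tilde\varphi_i(L_it)+\sum_{i\in I}\sigma_i(L_it).$$
Let $\Omega:=\Z^2$ in Case 4, and let
$$\Omega:=\{(n,m):\ e(n,0)=1,\ e(0,m)=0\}$$
in Case 3. In both cases, for $t\in\Omega$ we have $\sigma_i(L_it)=U(L_it)$ for all $i\in I$. The next lemma shows that only these $t$ contribute to the averages.

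\begin{lemma}
\label{switch}
With probability $1-o(1)$, for every $k$ we have
$$\Big|\avg_{t\in Q_k}1_\Omega(t)-c\Big|\le\delta,\qquad
\Big|\avg_{t\in Q_k}1_{\Omega^c}(t)(-1)^{\Sigma(t)}\Big|\le\delta .$$
\end{lemma}

\begin{proof}
There is nothing to prove in Case 4. In Case 3, the density of $\Omega$ in $Q_k$ is the product of the proportion of $n\in[N_k]$ with $e(n,0)=1$ and the proportion of $m\in[M_k]$ with $e(0,m)=0$. Each proportion has mean $1/2$ and variance at most $D/\Lambda$. So the first inequality holds with probability $1-o(1)$.

For the second, condition on all choices except the values of $a$ and $b$. Then $\Sigma(n,m)$ is a constant plus
$$(1+e(n,0))\,a(n)+e(0,m)\,b(m)+(1+e(0,m))\,a(0)+e(n,0)\,b(0).$$
If $t=(n,m)\notin\Omega$, then at least one of $a(n)$, $b(m)$ has coefficient $1$ here. Let $t'=(n',m')$, and suppose that $n$, $m$, $|n-n'|$, $|m-m'|$ are all at least $D$. Then this variable is independent of all other variables occurring in $\Sigma(t)+\Sigma(t')$, and so $(-1)^{\Sigma(t)+\Sigma(t')}$ has conditional mean zero. The pairs $(t,t')\in Q_k^2$ that violate one of the four conditions have proportion at most $6D/\Lambda$. Hence the second average in the lemma has second moment at most $6D/\Lambda$. Chebyshev's inequality and a union bound over $k$ finish the proof.
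\end{proof}

With probability at least $1-\delta-o(1)$, the conclusions of Lemmas \ref{pattern}, \ref{staircase} and \ref{switch} all hold. Fix such an outcome.

The term of \eqref{four} which is missing in Case 3 is itself given by a pattern. Indeed, $U(L_{00}t)=\Psi^\flat(\chi(t))$, where
$$\Psi^\flat:=a(0)+b(0)+\sum_{k=1}^K\rho_k(0)\rho_k'(0)\Psi_k\in\PP .$$
Put $\Psi^*:=\Psi^\sharp+\Psi^\flat$ in Case 3, and $\Psi^*:=\Psi^\sharp$ in Case 4. By \eqref{four} and Lemma \ref{staircase}(a), for each $k$ and each $t\in\Omega\cap Q_k$ that satisfies \eqref{noise} we have
$$\Sigma(t)=\Psi^*(\chi(t))+\Psi_k(\chi(t))\,r_k(t).$$
The pattern $\Psi^*$ does not depend on $k$. Given $\beta\in\F$, use Lemma \ref{staircase}(b) to select $k$ with $\Psi_k=\Psi^*+\beta$. Then $\Sigma(t)=\beta$ for all but at most $4\delta|Q_k|$ points of $\Omega\cap Q_k$. Together with Lemma \ref{switch}, this gives
$$\big|A_{N_k,M_k}(\varphi')-(-1)^\beta c\big|\le8\delta+2\delta=\epsilon .$$
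Using both values of $\beta$, we see that $\varphi'\in O(\cS,\epsilon)$.

For large $\Lambda$, this and Lemma \ref{close} prove \eqref{goal} for the balanced field $\varphi'$. By Section \ref{sec:indep}, the proof of Proposition \ref{step} is complete, and with it that of Theorem \ref{main2}.

\begin{remark}
Nonlinear iterates do not restore convergence. For any $j,j'\in\N$, Theorem \ref{main2} holds with $T_{i_1}^{n^j}S_{i_2}^{m^{j'}}$ in \eqref{gen}. To see this, replace $[N]\times[M]$ throughout by its image under $(n,m)\mapsto(n^j,m^{j'})$. The $L^2$ convergence and Lemmas \ref{pattern} and \ref{switch} only use that this image is a product of two large sets of positive integers. Define $\rho_k,\rho_k'$ using the lengths $N_k^j,M_k^{j'}$, which again satisfy \eqref{stair}. In Lemma \ref{staircase}, call $k$ active if $\nu_k\le(\delta N_k)^j+1$ and $\nu'_k\le(\delta M_k)^{j'}+1$. This has probability at least $\delta^{j+j'}$, which replaces $\delta^2$ in \eqref{rep}.
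\end{remark}

\section{The Case 2 in the Walsh model}
\label{sec:walsh}

Let $\W$ be the group of finitely supported sequences $n=(n_1,n_2,\dots)$ with digits in $\F$. Let $\W_N$ be the subgroup where $n_j=0$ for all $j>N$, and put $\Gamma:=\W^2$. In this setting digits are homomorphisms, and two functions are enough.

\begin{theorem}
\label{walsh}
There are commuting probability preserving actions $T,S$ of $\Gamma$ on a space $(X,\mu)$, and a measurable function $f:X\to\{-1,1\}$, such that for almost every $x$ the upper and lower limits of
$$\avg_{t\in\W_N\times\W_M}f(T^tx)f(S^tx),$$
as $\min(N,M)\to\infty$, differ by at least $1/8$.
\end{theorem}

For $\varphi:\Gamma^2\to\F$ and $z=(\tau,v)\in\Gamma^2$ define
$$B_{N,M}\varphi(z):=\avg_{t\in\W_N\times\W_M}(-1)^{\varphi(\tau+t,v)+\varphi(\tau+t,v+t)} .$$
We say that a function on $\Gamma$ or $\Gamma^2$ has depth $P$ if it depends only on the first $P$ digits of each of its arguments in $\W$.

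\begin{proposition}
\label{wstep}
Let $\varphi$ have depth $P$. There are $P'>P$ and a function $\varphi'$ of depth $P'$ such that
\begin{itemize}
\item[(a)] $B_{N,M}\varphi'=B_{N,M}\varphi$ whenever $N,M\le P$;
\item[(b)] for every $z$, two of the numbers $B_{N,M}\varphi'(z)$ with $P<N,M\le P'$ differ by $1/8$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Psi_1,\dots,\Psi_K$ be all functions $\Gamma\to\F$ of depth $P$. Put $N_k:=P+4+k$, $M_k:=P+K+1-k$ and $P':=P+K+4$. For $t=(n,m)\in\Gamma$ let
$$q_k(t):=n_{N_k}m_{M_k},\qquad\lambda_j(t):=n_{P+j}\quad(1\le j\le4).$$
Define
\begin{align*}
U_1(\tau,v)&:=\lambda_3(v)+\sum_k\Psi_k(\tau)\,q_k(\tau+v),\\
U_2(\tau,v)&:=\lambda_4(\tau+v)+\sum_k\Psi_k(\tau)\big(q_k(\tau)+q_k(v)\big),\\
e(\tau,v)&:=\lambda_1(\tau)+\lambda_2(v),
\end{align*}
and let $\varphi':=\varphi+eU_1+(1+e)U_2$. The added terms do not depend on the first $P$ digits of the two components of $v$. This proves (a).

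Fix $z$ and $k$, let $t\in\W_{N_k}\times\W_{M_k}$, and write $z_1:=(\tau+t,v)$ and $z_2:=(\tau+t,v+t)$. We have
$$e(z_1)=e(z)+\lambda_1(t),\qquad e(z_2)=e(z)+\lambda_1(t)+\lambda_2(t).$$
If $e(z_1)=0$, then changing the digit $\lambda_4(t)$ changes $\varphi'(z_1)$ but not $\varphi'(z_2)$. If $e(z_1)=e(z_2)=1$, then changing the digit $\lambda_3(t)$ changes $\varphi'(z_2)$ but not $\varphi'(z_1)$. These two sets of $t$ therefore contribute nothing to $B_{N_k,M_k}\varphi'(z)$.

The remaining $t$ satisfy $e(z_1)=1$ and $e(z_2)=0$, a condition which fixes the two digits $\lambda_1(t),\lambda_2(t)$. Since $q_l$ is a product of two linear forms,
$$q_l(\tau+v+t)+q_l(\tau+t)+q_l(v+t)=q_l(t)+q_l(\tau+v)+q_l(\tau)+q_l(v).$$
For the remaining $t$ we thus obtain
$$\varphi'(z_1)+\varphi'(z_2)=\varphi(z_1)+\varphi(z_2)+U_1(z_1)+U_2(z_2)=\Theta(\tau+t)+\sum_l\Psi_l(\tau+t)q_l(t),$$
where
$$\Theta(y):=\varphi(y,v)+\varphi(y,y+\tau+v)+\lambda_3(v)+\lambda_4(\tau+v)+\sum_l\Psi_l(y)\big(q_l(\tau+v)+q_l(\tau)+q_l(v)\big).$$
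The function $\Theta$ has depth $P$ and does not depend on $k$. On $\W_{N_k}\times\W_{M_k}$ we have $q_l=0$ for $l\ne k$. Also $q_k=1$ on a quarter of this group, independently of the first $P$ digits and of $\lambda_1,\lambda_2$. Hence
$$B_{N_k,M_k}\varphi'(z)=\frac1{16}\avg_{y\in\W_P^2}(-1)^{\Theta(y)+\Psi_k(y)}+\frac3{16}\avg_{y\in\W_P^2}(-1)^{\Theta(y)} .$$
The two indices with $\Psi_k=\Theta$ and $\Psi_k=\Theta+1$ give (b).
\end{proof}

To deduce Theorem \ref{walsh}, start with $\varphi^0=0$ and $P_0=1$, and iterate Proposition \ref{wstep} to get functions $\varphi^j$ of depth $P_j$. Let $X_j$ be the set of all $\varphi:\Gamma^2\to\F$ such that, for every $z$, two of the numbers $B_{N,M}\varphi(z)$ with $P_{j-1}<N,M\le P_j$ differ by $1/8$. Each $X_j$ is compact and shift invariant, and $\varphi^J\in X_1\cap\dots\cap X_J$. Hence $X:=\bigcap_jX_j$ is nonempty. Since $\Gamma^2$ is abelian, $X$ carries a shift invariant probability measure $\mu$. We take $f(\varphi):=(-1)^{\varphi(0,0)}$, and let $T^t$ and $S^t$ be the shifts by $(t,0)$ and $(t,t)$.

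\section{Applications to recurrence and to oscillation inequalities}

Our first application is the failure of pointwise multiple recurrence along rectangles, even for large sets in mixing systems.

\begin{corollary}
There are a $\Z^4$ action with generators $T_0,T_1,S_0,S_1$, mixing of all orders, and a set $E$ of measure $1/2$, such that for almost every $x$
$$\liminf_{\min(N,M)\to\infty}\frac{\#\{(n,m)\in[N]\times[M]:\ T_{i_1}^nS_{i_2}^mx\in E\text{ for all }i\in\{0,1\}^2\}}{NM}=0 .$$
\end{corollary}

\begin{proof}
Use Case 4 of Theorem \ref{main2}, and let $E$ be the set where the common function $f_i$ equals $1$. The proportion above is at most $(1+A_{N,M}(x))/2$.
\end{proof}

By mixing, the same proportions tend to $1/16$ in $L^2(X)$.

The second application concerns the harmonic analytic route to convergence. In \cite[Section 6]{DT}, convergence over squares is derived from a bound $J^{1/4}$ for the oscillation over $J$ blocks of scales, and any bound $o(J^{1/2})$ would serve. Multi-parameter oscillation inequalities are also the main tool in \cite{BMSW}. For functions $F_i$ on $\Z^4$, with $i\in I=\{01,10,11\}$, put
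$$\mathcal A_{N,M}(z):=\avg_{t\in[N]\times[M]}\prod_{i\in I}F_i(z+L_it).$$
For these operators no gain over $J^{1/2}$ is possible, at any H\"older exponents.

\begin{corollary}
Let $1\le p_i<\infty$ and $1/p=\sum_{i\in I}1/p_i$. For each $J$ there are integers $u_1<\dots<u_{J+1}$ and nonzero finitely supported functions $F_i$ such that
$$\Big\|\Big(\sum_{j=1}^J\sup_{u_j\le N,M<u_{j+1}}|\mathcal A_{N,M}-\mathcal A_{u_j,u_j}|^2\Big)^{1/2}\Big\|_{\ell^p(\Z^4)}\ge\frac{32^{-1/p}}5\,J^{1/2}\prod_{i\in I}\|F_i\|_{\ell^{p_i}(\Z^4)} .$$
\end{corollary}

\begin{proof}
Take the measure $\mu$ on $X=V^{\Z^4}$ from Case 3. By \eqref{div} we can choose $u_1<\dots<u_{J+1}$ successively, and a set $Y\subset X$ with $\mu(Y)\ge1/2$, with the following property. For each $x\in Y$ and each $j\le J$, the averages $A_{N,M}(x)$ with $u_j\le N,M<u_{j+1}$ take a value above $1/5$ and a value below $-1/5$.

Put $u:=u_{J+1}$. By invariance of $\mu$, there is $x\in X$ whose shift by $z$ lies in $Y$ for at least half of the points with $|z|\le u$. Let $F_i(z):=(-1)^{x_i(z)}$ for $|z|\le2u$, and $F_i(z):=0$ otherwise. At each of those points all $J$ suprema are at least $1/5$. So the left hand side is at least $\frac15J^{1/2}\big(\frac12(2u+1)^4\big)^{1/p}$, while the product of the norms equals $(4u+1)^{4/p}$.
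\end{proof}

For linear iterates and commuting transformations, the only number of functions for which Conjecture \ref{FBL} with $k\ge2$ remains undecided is two.

\begin{question}
Let $T,S$ be commuting probability preserving actions of $\Z^2$, and let $f,g$ be bounded. Does
$$\avg_{t\in[N]\times[M]}f(T^tx)g(S^tx)$$
converge almost everywhere as $\min(N,M)\to\infty$?
\end{question}

By Theorem \ref{walsh}, a positive answer would have to use a property of $\Z$ that the Walsh group does not share.

\end{document}
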